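```latex
\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Clr}{\operatorname{Cl}_{\mathrm{r}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

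\begin{document}

\title[On sets of prime ends of a given kind]{On sets where a conformal map\\ has prime ends of a given kind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conformal map of the unit disc divides the unit circle into sets $E_1,E_2,E_3,E_4$ according to Carath\'eodory's four kinds of prime ends. We prove that a partition of the circle arises in this way if and only if $E_1$ is a $G_\delta$ set, $E_1\cup E_3$ is a dense $G_\delta$ set, and $E_3\cup E_4$ is a $G_{\delta\sigma}$ set of logarithmic capacity zero. In particular, the sets on which univalent functions fail to have radial limits are exactly the $G_{\delta\sigma}$ sets of logarithmic capacity zero.
\end{abstract}
\maketitle

\section{Introduction}

In~\cite{Car}, C.~Carath\'eodory showed that a conformal map of the unit disc~$\D$ onto a plane domain identifies the unit circle~$\T$ with the space of prime ends of the domain, and he sorted prime ends into four kinds. His classification can be read off from the boundary behaviour of the map. We state it for arbitrary continuous maps, since most of the maps in this paper are not holomorphic.

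\begin{definition}\label{D:kinds}
Let $f\colon\D\to\C$ be continuous and let $\zeta\in\T$. The \emph{cluster set} $\Cl(f,\zeta)$ consists of all limits, in the Riemann sphere, of sequences $f(z_n)$ with $z_n\to\zeta$. The \emph{radial cluster set} $\Clr(f,\zeta)$ is obtained by admitting only points $z_n$ of the radius ending at~$\zeta$. We say that, at $\zeta$, the map $f$ is of the
\begin{itemize}
\item \emph{first kind} if $\Cl(f,\zeta)$ is a single point;
\item \emph{second kind} if $\Clr(f,\zeta)$ is a single point and $\Cl(f,\zeta)$ is not;
\item \emph{third kind} if $\Clr(f,\zeta)=\Cl(f,\zeta)$ is not a single point;
\item \emph{fourth kind} if $\Clr(f,\zeta)$ is neither a single point nor equal to $\Cl(f,\zeta)$.
\end{itemize}
The set where $f$ is of the $m$-th kind is denoted by $E_m(f)$.
\end{definition}

If $f$ is univalent, that is, holomorphic and injective, then $\Cl(f,\zeta)$ is the impression of the prime end corresponding to~$\zeta$, and $\Clr(f,\zeta)$ is the set of its principal points; see \cite[Chapter~9]{CL} or \cite[Chapter~2]{Pom}. So these are Carath\'eodory's kinds. The set $E_3(f)\cup E_4(f)$ is the set where $f$ has no radial limit.

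Two classical theorems restrict the sets $E_m(f)$. A.~Beurling~\cite{Beu} proved that $E_3(f)\cup E_4(f)$ has logarithmic capacity zero, and E.~F.~Collingwood's maximality theorem~\cite{Col} says that $E_2(f)\cup E_4(f)$ is meagre. Here we determine all the restrictions.

Results of this type go back to Z.~Zahorski~\cite{Zah}, who identified the sets of non-differentiability of Lipschitz functions on the line as the $G_{\delta\sigma}$ sets of measure zero. S.~V.~Kolesnikov~\cite{Kol} proved that the sets where bounded holomorphic functions have no radial limit are likewise the $G_{\delta\sigma}$ sets of measure zero. The corresponding question for univalent functions is Problem~(4) in G.~A.~Karagulyan's list of open problems in~\cite{Kar}. We answer it, and we prescribe all four sets $E_m(f)$ at the same time.

One step of our method comes from a paper on a different subject. M.~Rmoutil and T.~Z\"urcher~\cite{RZ} construct, for every $F_{\sigma\delta}$ set of measure zero, a monotone absolutely continuous function whose lower scaled oscillation $\lip$ is infinite exactly on that set. Section~\ref{S:plan} explains what we take from them.

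Some further work is close to ours. The distribution of the four kinds within the space of prime ends was studied by Collingwood and G.~Piranian~\cite{CP} and by Piranian~\cite{Pir}. We claim no novelty for that topological side of the problem, nor for the necessity of our conditions. What is new, as far as we know, is that the sets are prescribed on~$\T$ itself, and not merely up to a homeomorphism. Building slit domains from logarithmic potentials is a classical device in the theory of starlike functions. It is also standard to construct a quasiconformal map first and to correct it afterwards. For the use of such tools with compact sets of capacity zero, see C.~J.~Bishop's interpolation theorem for conformal maps~\cite{Bis}.

\section{The main result and the plan of its proof}\label{S:plan}

We call a set \emph{polar} if its outer logarithmic capacity is zero.

\begin{theorem}[main result]\label{T:main}
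Let $E_1,E_2,E_3,E_4$ be pairwise disjoint sets whose union is~$\T$. There is a univalent function $f\colon\D\to\C$ with $E_m(f)=E_m$ for $m=1,2,3,4$ if and only if
\begin{enumerate}[(A)]
\item\label{C:A} $E_1$ is a $G_\delta$ set;
\item\label{C:B} $E_1\cup E_3$ is a dense $G_\delta$ set;
\item\label{C:C} $E_3\cup E_4$ is a polar $G_{\delta\sigma}$ set.
\end{enumerate}
In that case, for every $\eps>0$, the function can be chosen so that $|f(z)-z|<\eps$ for all $z\in\D$.
\end{theorem}

\begin{corollary}\label{Cor}
For a set $E\subseteq\T$, the following are equivalent.
\begin{enumerate}[(a)]
\item\label{c:a} $E$ is a polar $G_{\delta\sigma}$ set.
\item\label{c:b} $E$ is the set where some univalent function has no radial limit.
\item\label{c:c} $E$ is the subset of $\T$ on which the Taylor series of some bounded univalent function diverges.
\item\label{c:d} $E$ is the subset of $\T$ on which some power series $\sum c_nz^n$ with $\sum n|c_n|^2<\infty$ diverges.
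\end{enumerate}
In \ref{c:b} it makes no difference whether $\infty$ is admitted as a limit.
\end{corollary}

The rest of this section is informal, and the proofs do not depend on it.

Our proof shares two features with the construction in~\cite{RZ}, from which we borrow the second. First, the Borel set is encoded in a tree of sets, so that membership depends on something happening infinitely often along a branch. Each vertex of the tree is given a region that contains everything its descendants will ever do. Second, the function is assembled from countably many blocks, and it is always the later block that has to be negligible near the closed sets belonging to the earlier ones. In~\cite{RZ} the blocks are added. Addition destroys univalence, so we compose them instead.

A single block is built as follows. We work in the lower half-plane and use a logarithmic potential to pull the boundary upwards, to infinite height over the given polar set (Lemma~\ref{L:stretch}). This is the only place where capacity matters. The part of the image above a given level splits into fingers, which split again at higher levels, and so the fingers form a tree.

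Each finger owns a vertical column in the target plane. Inside this column we narrow the finger, lead it up by a chosen \emph{amplitude}, lead it back, and turn it upwards again (Lemma~\ref{L:fold}). The space above its end is then free, and it is divided into columns for the children. This keeps the map injective however the amplitudes are chosen.

Along an infinite branch the columns shrink to a half-line. The radial cluster set is a segment whose length is the upper limit of the amplitudes on the branch, whereas the full cluster set also feels the amplitudes on neighbouring branches. By choosing the amplitudes suitably we produce all four kinds on a given compact set, and continuity off it (Lemma~\ref{L:block}).

The complement of $E_1$ is only a countable union of compact sets. We treat these one after another, each time without changing the cluster sets at points already treated (Lemma~\ref{L:step}). Every step is quasiconformal with an absolute constant, and it is conformal outside a thin annulus. Hence holomorphy can be restored by a homeomorphism of the target that is close to the identity, and such a correction does not change the kinds.

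\section{Preliminaries}

We identify $\C$ with $\R^2$ and write
\[
\HH=\{z:\Im z<0\},\qquad H=(0,1)\times(-\infty,0),\qquad S=(0,1)\times(0,\infty).
\]
The \emph{sides} of $H$ are the half-lines $\{0\}\times(-\infty,0)$ and $\{1\}\times(-\infty,0)$. For maps defined on $\HH$ or $H$, cluster sets and kinds at real points are defined as in Definition~\ref{D:kinds}, with vertical half-lines in place of radii. The word ``limit'' alone means the unrestricted limit.

An \emph{embedding} is a continuous injective map. A \emph{homothety} is a map $w\mapsto\lambda w+c$ with ratio $\lambda>0$. A \emph{column} is a set $J\times(b,\infty)$, where $J$ is a bounded open interval; it has \emph{width} $|J|$ and \emph{base} $J\times\{b\}$, at \emph{height}~$b$. The symbols $K_1,K_2,K_3$ denote absolute constants.

Two observations will be used repeatedly. Let $g$ be bounded and continuous. If $\tilde g-g$ has limit $0$ at $\zeta$, then $\tilde g$ and $g$ have the same cluster sets at~$\zeta$. If $\Theta$ is continuous and injective on a set containing both the range of $g$ and $\Cl(g,\zeta)$, then the cluster sets of $\Theta\circ g$ at $\zeta$ are the images under $\Theta$ of those of~$g$. In both cases the kind at $\zeta$ is unchanged.

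We need three published results.

\begin{fact}[{Beurling \cite{Beu}; see also \cite[Chapter~9]{Pom}}]\label{F:Beurling}
If $f=\sum c_nz^n$ is univalent in $\D$, or if $\sum n|c_n|^2<\infty$, then $f$ has a finite radial limit at every point of $\T$ outside a polar set.
\end{fact}

\begin{fact}[{see \cite[Chapter~5]{AG}}]\label{F:polar}
If $X\subseteq\C$ is bounded and polar, there is a finite positive measure $\nu$ with compact support such that $\int\log(1/|x-s|)\,d\nu(s)=\infty$ for every $x\in X$. Countable sets, countable unions of polar sets, and images of polar sets under locally conformal maps are polar. Polar subsets of $\R$ have Lebesgue measure zero.
\end{fact}

\begin{fact}[{see \cite[Chapter~V]{Ahl}}]\label{F:Beltrami}
For every $K\geq1$ there are $p>2$ and $C>0$ with the following property. If $\kappa$ is measurable, $|\kappa|\leq(K-1)/(K+1)$, and $\kappa$ vanishes outside a bounded measurable set $X$, then there is a quasiconformal homeomorphism $\Psi$ of $\C$ with complex dilatation $\kappa$ such that
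\[
|\Psi(w)-w|\leq C\area(X)^{1/p}|w|^{1-2/p}\qquad(w\in\C).
\]
\end{fact}

The easy half of the main theorem is classical. We include the argument.

\begin{lemma}\label{L:nec}
If $f$ is univalent, the sets $E_m=E_m(f)$ satisfy \ref{C:A}, \ref{C:B} and~\ref{C:C}.
\end{lemma}

\begin{proof}
We use the spherical distance $d$. For every $k$, the set of $\zeta$ with $\diam\Cl(f,\zeta)<1/k$ is open. This gives~\ref{C:A}. Next,
\begin{equation}\label{E:Borel}
E_3\cup E_4=\bigcup_k\bigcap_n\ \bigcup_{r,r'\in(1-1/n,1)}\bigl\{\zeta: d\bigl(f(r\zeta),f(r'\zeta)\bigr)>1/k\bigr\}
\end{equation}
is a $G_{\delta\sigma}$ set, and it is polar by Fact~\ref{F:Beurling}.

For \ref{C:B}, take $n\geq1$ and members $B,B'$ of a fixed countable base of the sphere with $\overline{B'}\subseteq B$. The set $V$ of those $\zeta$ for which $f(r\zeta)\in B$ for some $r\in(1-1/n,1)$ is open. The set
\[
\bigl\{\zeta\notin V:\Cl(f,\zeta)\cap\overline{B'}\neq\emptyset\bigr\}
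\]
is closed and lies in $\overline V\setminus V$, so it is nowhere dense. The union of these countably many sets is the set where $\Cl(f,\zeta)\neq\Clr(f,\zeta)$, which is $E_2\cup E_4$. Now apply the Baire category theorem.
\end{proof}

\section{Proofs}

The first two lemmas provide the ingredients of a block, and Lemma~\ref{L:block}, which contains the main work, puts them together. Lemma~\ref{L:step} fits blocks into the disc. The main theorem then follows by iteration.

\begin{lemma}\label{L:stretch}
Let $M\subseteq[0,1]$ be compact and let $X\subseteq M\cap(0,1)$ be polar. There is a smooth $2$-quasiconformal embedding $F\colon H\to(0,1)\times\R$ with the following properties.
\begin{enumerate}[(i)]
\item\label{s:1} $F(z)=z$ if $\Im z\leq-1$, and also near every point of the sides of~$H$. We extend $F$ to the sides as the identity.
\item\label{s:2} For every $x\in[0,1]$, as $y\uparrow0$, the value $\Im F(x+iy)$ increases strictly to a limit $U(x)\in[0,\infty]$, and $\Re F(x+iy)$ tends to a limit $\xi(x)$. The function $\xi$ is nondecreasing. The function $U$ is lower semicontinuous, finite almost everywhere, and infinite on~$X$.
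\item\label{s:3} $F$ has a finite limit at every point of $[0,1]\setminus M$.
\item\label{s:4} If $t\geq0$, if $(c,d)$ is a component of $\{U>t\}$, and if $z\in H$ satisfies $c<\Re z<d$ and $\Im F(z)\geq t$, then $\xi(c)<\Re F(z)<\xi(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the intervals $[2^{-m-1},2^{-m}]$, $m\geq1$, and their mirror images about $1/2$ as $L_1,L_2,\dotsc$. The concentric intervals $2L_j$ of double length form a locally finite family in $(0,1)$. Choose smooth functions $\chi_j\colon\C\to[0,1]$ that equal $1$ near $L_j$ and are supported in $2L_j\times[-|L_j|,|L_j|]$.

If $X\cap L_j=\emptyset$, put $\mu_j=0$. Otherwise take $\nu$ from Fact~\ref{F:polar} for the set $X\cap L_j$. Let $\mu_j$ be the image of $\nu$ under a Borel map that sends each $s\in\C$ to a nearest point $s'$ of $M\cap L_j$. For $x\in X\cap L_j$ we have $|x-s'|\leq2|x-s|$, so the potential of $\mu_j$ is still infinite on $X\cap L_j$.

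For $z=x+iy\in\HH$, the number $i(z-s)$ has positive real part whenever $s$ is real. Using the principal logarithm, we define
\[
u_j(z)=i\int\log\frac{2}{i(z-s)}\,d\mu_j(s).
\]
Then
\[
\Re u_j=\int\arctan\frac{x-s}{|y|}\,d\mu_j(s),\qquad \Im u_j=\int\log\frac2{|z-s|}\,d\mu_j(s),
\]
and $u_j'=\int (i(z-s))^{-1}d\mu_j(s)$ has nonnegative real part. The support of $\nabla\chi_j$ is compact and disjoint from $L_j$. So, after multiplying $\mu_j$ by a small positive number, we have $|u_j||\nabla\chi_j|\leq2^{-j}/4$ in~$\HH$. Set
\[
F(z)=z+\sum_j\chi_j(z)u_j(z).
\]
The sum is locally finite in $(0,1)\times(-\infty,0]$, and \ref{s:1} holds because of the supports of the~$\chi_j$.

Differentiation gives $\Re\partial F\geq7/8$ and $|\bar\partial F|\leq1/8$. Integrating along a segment, we obtain
\begin{equation}\label{E:mono}
\Re\Bigl[\bigl(F(z)-F(z')\bigr)\overline{(z-z')}\Bigr]\geq\tfrac34|z-z'|^2
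\end{equation}
for all $z,z'$ in $H$ or on its sides. Thus $F$ is injective and $2$-quasiconformal. By \eqref{E:mono}, $\Im F$ increases strictly on vertical lines, and $\Re F$ increases strictly, from $0$ to $1$, on horizontal ones. In particular, $F$ maps $H$ into $(0,1)\times\R$.

The limit $\xi(x)$ exists by dominated convergence, and it is nondecreasing in~$x$. The function $U$ is a supremum of continuous functions. It vanishes at $0$ and $1$, and by monotone convergence
\[
U(x)=\sum_j\chi_j(x)\int\log\frac2{|x-s|}\,d\mu_j(s)\qquad(0<x<1).
\]
All terms are nonnegative and integrable in $x$, and the sum is locally finite. This proves~\ref{s:2}.

Each $u_j$ extends continuously to $\R\setminus M$, which gives \ref{s:3} at interior points. If an endpoint of $[0,1]$ is not in $M$, then $\mu_j=0$ for all $L_j$ close to it, so $F$ is the identity near it.

For \ref{s:4}, note that $U(c)\leq t$. Let $z=x+iy$, and let $z'$ tend vertically to $c$ in~\eqref{E:mono}. We get
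\[
\bigl(\Re F(z)-\xi(c)\bigr)(x-c)+\bigl(\Im F(z)-U(c)\bigr)y\geq\tfrac34|z-c|^2>0.
\]
The second summand is at most $0$ and $x>c$, so $\Re F(z)>\xi(c)$. The same argument at $d$ gives $\Re F(z)<\xi(d)$.
\end{proof}

\begin{lemma}\label{L:fold}
For all $a\geq0$ and $L_0>0$ there are $L\geq L_0$ and a $K_1$-Lipschitz, $K_1$-quasiconformal embedding $\varphi\colon S\to S$ such that
\begin{enumerate}[(i)]
\item the continuous extension of $\varphi$ to the base of $S$ is the identity;
\item on $(0,1)\times[L,\infty)$, the map $\varphi$ is a homothety of ratio at most $1/5$ that sends height $L$ to height~$2$;
\item $\Im\varphi\leq a+3$ on $(0,1)\times(0,L]$, and $\Im\varphi\geq a$ on some segment $(0,1)\times\{y_0\}$ with $0<y_0<L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=\max\{L_0,\log5\}$ and $\lambda=e^{-s}$. On $(0,1)\times(0,s]$ put
\[
\varphi(x+iy)=xe^{-y}+i(1-e^{-y}).
\]
The differential is $e^{-y}$ times a shear of size at most~$1$. The image lies below height $1$ and ends in the segment $(0,\lambda)\times\{1-\lambda\}$. We cut the rest of $S$ by horizontal segments into five consecutive parts and map them, in this order, onto
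\begin{enumerate}[(1)]
\item the rectangle $(0,\lambda)\times[1-\lambda,a+2]$, traversed upwards;
\item the upper half of the annulus with centre $3\lambda/2+i(a+2)$ and radii $\lambda/2$ and $3\lambda/2$;
\item the rectangle $(2\lambda,3\lambda)\times[2,a+2]$, traversed downwards (this part is absent if $a=0$);
\item the lower half of the annulus with centre $7\lambda/2+2i$ and the same radii;
\item the half-strip $(4\lambda,5\lambda)\times[2,\infty)$, traversed upwards.
\end{enumerate}
On parts (1), (3) and (5) we use maps $w\mapsto\pm\lambda w+c$, which determines the lengths of these parts. Parts (2) and (4) are unit squares, and on them we use orientation-preserving maps that are affine in polar coordinates. The maps agree along the cuts. Their images lie in $S$ and meet only along the images of the cuts. The differential and the dilatation are bounded by absolute constants. Let $L$ be the height at which part~(5) begins, and let $y_0$ be the height at which part~(1) ends.
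\end{proof}

\begin{lemma}\label{L:block}
Let $N\subseteq[0,1]$ be compact and let $G\subseteq D\subseteq N\cap(0,1)$. Suppose that $D$ is a polar $G_{\delta\sigma}$ set and that $G$ is a $G_\delta$ set whose closure contains the interior of~$N$. Then there is a $K_2$-quasiconformal embedding $h\colon H\to(0,1)\times(-\infty,7)$ such that
\begin{enumerate}[(i)]
\item\label{b:1} $h(z)=z$ if $\Im z\leq-1$, and also near every point of the sides of~$H$;
\item\label{b:2} $h$ has a limit at every point of $[0,1]\setminus N$;
\item\label{b:3} $\diam\Cl(h,x)\geq1$ for every $x\in N$;
\item\label{b:4} $\Clr(h,x)$ is a single point if $x\in(0,1)\setminus D$, is a segment of length in $(0,1/2]$ if $x\in D\setminus G$, and equals $\Cl(h,x)$ if $x\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a countable set $P\subseteq(0,1)\setminus N$ whose accumulation points are exactly the points of $N\cap\overline{(0,1)\setminus N}$. Then $N\cup P$ is compact, and the assumption on $G$ gives
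\begin{equation}\label{E:dense}
N\subseteq\overline G\cup\overline P.
\end{equation}
Let $F$, $U$ and $\xi$ be given by Lemma~\ref{L:stretch} for $M=N\cup P$ and $X=D\cup P$.

Write $D=\bigcup_{k\geq0}D_k$, where the $D_k$ are $G_\delta$ sets and $D_0=G$. Write $D_k=\bigcap_jO_{k,j}$ with open sets $\R=O_{k,0}\supseteq O_{k,1}\supseteq\dotsb$.
\medskip

\emph{Step 1: the tree.} Each vertex $\sigma$ will have an open interval $I_\sigma$, two levels $t_\sigma<t'_\sigma$, a set $S_\sigma$, and a $K_1$-Lipschitz, $K_1$-quasiconformal embedding $\Phi_\sigma\colon S_\sigma\to\C$. On $S_\sigma\cap\{\Im w\geq t'_\sigma\}$, the map $\Phi_\sigma$ will be a homothety of ratio at most~$1$. The root $o$ has generation $0$ and
\[
I_o=(0,1),\quad t_o=-\infty,\quad t'_o=0,\quad S_o=(0,1)\times\R,\quad\Phi_o=\id.
\]

Suppose that $\sigma$ has been constructed. It receives one child $\tau$ for each component $I_\tau=(c,d)$ of $\{U>t'_\sigma\}$ contained in $I_\sigma$. We set
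\[
t_\tau=t'_\sigma,\qquad S_\tau=\bigl(\xi(c),\xi(d)\bigr)\times(t_\tau,\infty),\qquad Q_\tau=\Phi_\sigma(S_\tau).
\]
The columns $S_\tau$ of the children are nonempty by Lemma~\ref{L:stretch}\,\ref{s:4}. They are pairwise disjoint subsets of $S_\sigma$ because $\xi$ is nondecreasing. The set $Q_\tau$ is the column reserved for $\tau$ and all its descendants. Let $\omega_\tau$ be its width and $b_\tau$ the height of its base.

Next we define the amplitude $a_\tau\in[0,1]$. For a vertex $\sigma$ of generation $n$, let $m_k(\sigma)$ be the largest $j\leq n$ with $I_\sigma\subseteq O_{k,j}$. Call a child $\tau$ of $\sigma$ \emph{$k$-active} if $m_k(\tau)>m_k(\sigma)$.
\begin{itemize}
\item If $I_\tau$ meets $N$, let $a_\tau=2^{-k}$ for the least $k$ such that $\tau$ is $k$-active, and let $a_\tau=0$ if there is no such~$k$.
\item If $I_\tau$ misses $N$, let $a_\tau=1$ if $\sigma=o$ or $I_\sigma$ meets $N$, and let $a_\tau=0$ otherwise.
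\end{itemize}

Let $R$ be the homothety of $S$ onto $S_\tau$, and let $\ell$ be its ratio. Take $\varphi$ and $L$ from Lemma~\ref{L:fold} with $a=a_\tau/\omega_\tau$ and $L_0=1/\ell$, and put
\[
\Phi_\tau=\Phi_\sigma\circ R\circ\varphi\circ R^{-1},\qquad t'_\tau=t_\tau+L\ell\geq t_\tau+1.
\]
Since $\Phi_\sigma$ is a homothety of ratio at most $1$ on $S_\tau$, the map $\Phi_\tau$ has the required properties. It maps $S_\tau$ into $Q_\tau$, and it agrees with $\Phi_\sigma$ on the base of~$S_\tau$. This completes the recursion.

Vertices of the first generation have $\omega_\tau\leq1$ and $b_\tau=0$. For a child $\tau$ of $\sigma\neq o$, Lemma~\ref{L:fold} gives
\begin{equation}\label{E:geom}
Q_\tau\subseteq Q_\sigma,\qquad\omega_\tau\leq\omega_\sigma/5,\qquad b_\tau=b_\sigma+2\omega_\sigma.
\end{equation}
\medskip

\emph{Step 2: the map.} Define
\[
B_\sigma=\{z\in H:\Re z\in I_\sigma,\ \Im F(z)>t_\sigma\},\qquad B'_\sigma=\{z\in B_\sigma:\Im F(z)\leq t'_\sigma\}.
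\]
By Lemma~\ref{L:stretch}\,\ref{s:4}, we have $F(B_\sigma)\subseteq S_\sigma$. Since $\Im F(z)<U(\Re z)$, the set $B_\sigma\setminus B'_\sigma$ is the disjoint union of the sets $B_\tau$ over the children $\tau$ of~$\sigma$. The levels tend to infinity with the generation, so the sets $B'_\sigma$ form a partition of~$H$. We put
\[
h=\Phi_\sigma\circ F\quad\text{on }B'_\sigma.
\]
Property \ref{b:1} is inherited from $F$.

For $\tau\neq o$, we have $h(B_\tau)\subseteq Q_\tau$ by~\eqref{E:geom}. As $\Phi_\sigma$ is injective, the columns $Q_\tau$ of the children of $\sigma$ are disjoint from each other and from $h(B'_\sigma)$. Hence $h$ is injective.

Let $z\in B'_\sigma$. If $\Im F(z)<t'_\sigma$, then $h=\Phi_\sigma\circ F$ near~$z$. If $\Im F(z)=t'_\sigma$, then $\Re z\in I_\tau$ for a child $\tau$, and $F(z)$ lies on the base of~$S_\tau$. A neighbourhood of $z$ is then covered by $B'_\sigma\cup B'_\tau$, and the two definitions match along this base. Thus $h$ is locally Lipschitz and $2K_1$-quasiconformal.

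For $\sigma\neq o$, Lemma~\ref{L:fold} gives
\begin{equation}\label{E:piece}
b_\sigma\leq\Im h\leq b_\sigma+a_\sigma+3\omega_\sigma\quad\text{on }B'_\sigma.
\end{equation}
Let $a^*_\sigma$ be the supremum of the amplitudes of $\sigma$ and its descendants. By \eqref{E:geom} and~\eqref{E:piece},
\begin{equation}\label{E:future}
h(B_\sigma)\subseteq Q_\sigma\cap\{\Im w< b_\sigma+a^*_\sigma+6\omega_\sigma\}.
\end{equation}
Applied to the first generation, this shows that $\Im h<7$ on $H$.

We record two consequences of the monotonicity of $\Im F$ on vertical lines. If $x\in I_\sigma$, then $B_\sigma$ contains all points of $H$ close to~$x$. Further, Lemma~\ref{L:fold} gives the following for $\sigma\neq o$.
\begin{enumerate}
\item[$(*)$] If $x\in I_\sigma$ and $U(x)>t'_\sigma$, then the vertical half-line below $x$ contains two points with $t_\sigma\leq\Im F\leq t'_\sigma$, one with $\Im h=b_\sigma$ and one with $\Im h\geq b_\sigma+a_\sigma$.
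\end{enumerate}
The vertices $\sigma$ with $x\in I_\sigma$ form the \emph{branch of $x$}; for $x=0$ and $x=1$, the branch consists of the root. The branch is infinite exactly when $U(x)=\infty$.
\medskip

\emph{Step 3: points with $U(x)<\infty$.} Such a point is not in $D$. Let $\sigma$ be the last vertex of its branch, so that $t_\sigma<U(x)\leq t'_\sigma$. If $0<x<1$, the vertical half-line below $x$ eventually stays in $B'_\sigma$. Along it $F$ converges, and $\Phi_\sigma$ is Lipschitz. So $\Clr(h,x)$ is a single point.

Now let $x\in[0,1]\setminus N$. Since $U(x)<\infty$, we have $x\notin P$ as well, so $F$ has a limit at $x$, with imaginary part $U(x)$. Hence $\Phi_\sigma\circ F$ has a limit at~$x$. A point $z$ close to $x$ lies in $B_\sigma$ and satisfies $\Im F(z)<t'_\sigma+1$. So it belongs to $B'_\sigma$ or to $B'_\tau$ for a child $\tau$. In the second case, since $\Phi_\tau$ and $\Phi_\sigma$ agree on the base of $S_\tau$,
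\[
|h(z)-\Phi_\sigma(F(z))|\leq2K_1\bigl(\Im F(z)-t'_\sigma\bigr).
\]
The positive part of the right-hand side tends to $0$ as $z\to x$. Thus $h$ has a limit at~$x$.
\medskip

\emph{Step 4: points with $U(x)=\infty$.} Let $\sigma_0,\sigma_1,\dots$ be the branch of~$x$. The intersection of the intervals $I_{\sigma_n}$ is a connected set on which $U$ is infinite. It is therefore $\{x\}$, and $|I_{\sigma_n}|\to0$.

By \eqref{E:geom}, the bases of the columns $Q_{\sigma_n}$ converge to a point~$\beta$. The set $\Clr(h,x)$ is connected, so \eqref{E:piece} and $(*)$ determine it, while \eqref{E:future} bounds $\Cl(h,x)$:
\begin{equation}\label{E:cluster}
\Clr(h,x)=\bigl[\beta,\ \beta+i\limsup_n a_{\sigma_n}\bigr],\qquad
\Cl(h,x)\subseteq\bigl[\beta,\ \beta+i\lim_n a^*_{\sigma_n}\bigr].
\end{equation}

If $x\notin N$, then $I_{\sigma_n}$ misses $N$ for large~$n$. Hence $a^*_{\sigma_n}=0$ for large $n$, and $h$ has a limit at~$x$. Together with Step~3, this proves~\ref{b:2}.

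If $x\in N$, all the amplitudes on the branch are given by the first rule. For fixed $k$, the sequence $m_k(\sigma_n)$ is nondecreasing. As the intervals shrink to $x$, it is unbounded exactly when $x\in D_k$. So infinitely many $\sigma_n$ are $k$-active exactly when $x\in D_k$. It follows that
\[
\limsup_na_{\sigma_n}=
\begin{cases}
\max\{2^{-k}:x\in D_k\}&\text{if }x\in D,\\
0&\text{if }x\notin D.
\end{cases}
\]
This number equals $1$ for $x\in G$, and it lies in $(0,1/2]$ for $x\in D\setminus G$. Since $a^*_{\sigma_n}\leq1$, formula~\eqref{E:cluster} and Step~3 prove~\ref{b:4}.
\medskip

\emph{Step 5: proof of \ref{b:3}.} Let $x\in N$. If $x\in\overline G$, then arbitrarily close to $x$ there are points whose radial cluster sets have diameter~$1$, and we are done. By \eqref{E:dense}, we may therefore assume that $x\in\overline P$.

For $p\in P$, let $\tau(p)$ be the first vertex other than the root on the branch of $p$ whose interval misses~$N$. Its amplitude is~$1$. Fix $y_0<0$, and let $\sigma$ be the last vertex on the branch of $x$ with $t_\sigma\leq\Im F(x+iy_0)$. Then $\Im F(x+iy_0)<t'_\sigma$, since otherwise $U(x)>t'_\sigma$ and a child of $\sigma$ would also qualify.

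If $p\in P$ is close enough to $x$, then $p\in I_\sigma$ and $\Im F(p+iy_0)<t'_\sigma$. Either $\sigma$ is the root or $I_\sigma$ contains the point $x$ of $N$, so $\tau(p)$ is a proper descendant of~$\sigma$. Hence $t_{\tau(p)}\geq t'_\sigma$. By $(*)$, the segment from $p+iy_0$ to $p$ contains two points at which the values of $\Im h$ differ by at least~$1$. Such segments occur in every neighbourhood of $x$, and \ref{b:3} follows.
\end{proof}

\begin{lemma}\label{L:step}
Let $E_1,\dots,E_4$ be a partition of $\T$ satisfying \ref{C:A}, \ref{C:B} and~\ref{C:C}, and let $Z\subseteq Z'$ be closed sets disjoint from~$E_1$. Let $\gamma\colon\D\to\D$ be continuous, with a limit at every point of $\T\setminus Z$, and let $0<\eta<1$. Then there is a $K_3$-quasiconformal embedding $g\colon\D\to\D$ such that
\begin{enumerate}[(i)]
\item\label{t:1} $g(z)=z$ for $|z|\leq e^{-\eta}$;
\item\label{t:2} $|\gamma\circ g-\gamma|\leq\eta$, and $\gamma\circ g-\gamma$ has limit $0$ at every point of~$Z$;
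\item\label{t:3} $\Cl(g,\zeta)\subseteq\D$ for every $\zeta\in\T\setminus Z$;
\item\label{t:4} $g$ is of the first kind at every point of $\T\setminus Z'$, and of the $m$-th kind at every point of $E_m\cap(Z'\setminus Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $z\mapsto e^{-iz}$ takes $\HH$ onto $\D\setminus\{0\}$ and vertical half-lines onto radii. We use it to regard $\gamma$ as a $2\pi$-periodic function on $\HH$, and all subsets of $\T$ as periodic subsets of~$\R$. Put $W=\R\setminus Z$ and $\delta(z)=\min\{1,\dist(z,Z)\}$, with $\delta=1$ if $Z$ is empty.

Call an open disc $B$ centred on $\R$ \emph{good} if it misses $Z$, its radius is at most $\eta$, and
\[
\diam\gamma(B\cap\HH)\leq\eta\inf_B\delta.
\]
Let $4\rho(x)$ be the supremum of the radii of the good discs centred at $x$, and let $\rho(x)=0$ if there are none. A disc centred on $\R$ and contained in a good disc is good, so $\rho$ is $\frac14$-Lipschitz. By the assumption on $\gamma$, the function $\rho$ is positive exactly on~$W$.

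The set $E_3\cup E_4$ has empty interior. So there is a periodic set of \emph{division points} in $W\setminus(E_3\cup E_4)$, locally finite in $W$, that cuts $W$ into open intervals $A$ with
\[
\overline A\subseteq W,\qquad |A|\leq\tfrac1{10}\min_{\overline A}\rho.
\]
For each such $A$, consider the sets
\[
N=Z'\cap\overline A,\qquad D=(E_3\cup E_4)\cap N,\qquad G=E_3\cap N=(E_1\cup E_3)\cap N.
\]
By \ref{C:B}, $G$ is a $G_\delta$ set whose closure contains the interior of $N$. By \ref{C:C}, $D$ is a polar $G_{\delta\sigma}$ set, and it lies in~$A$. After a homothety, Lemma~\ref{L:block} gives an embedding of $A\times(-\infty,0)$ into $A\times(-\infty,7|A|)$. We choose these embeddings periodically, and we define $h\colon\HH\to\C$ to equal them on their half-strips and to be the identity elsewhere.

The map $h$ is the identity near every point of $\HH$ that lies below a division point. The same is true below a point of $Z$, because the intervals $A$ near that point are short. Hence $h$ is a $K_2$-quasiconformal embedding.

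By Lemma~\ref{L:block}, at the points of each $A$ the map $h$ is of the kind required in~\ref{t:4}. At a division point $q$, it has the radial limit~$q$. If $q\notin Z'$, then both adjacent blocks have the limit $q$, so $h$ is of the first kind. If $q\in Z'$, then $q\in E_2$, and $h$ is of the second kind by Lemma~\ref{L:block}\,\ref{b:3}.

It remains to push the image back into $\HH$. Let
\[
T(x+iy)=x+i\min\Bigl\{y,\ \frac{y-2\rho(x)}3\Bigr\},\qquad g=T\circ h.
\]
The map $T$ is a homeomorphism of $\C$, quasiconformal with an absolute constant. It fixes the points with $y\leq-\rho(x)$, and it maps the points with $y<\rho(x)$ to points with $y<-\rho(x)/3$. Since $\Im h<\rho(\Re h)$, the map $g$ is an embedding of $\HH$ into itself. Its cluster sets at points of $W$ lie in $\HH$, and it is of the same kind as $h$ at these points.

Suppose that $z=x+iy$ and $g(z)\neq z$. Then $x\in W$ and $y>-\rho(x)$. The point $h(z)$ has real part within $\rho(x)/10$ of $x$ and imaginary part at least $-\rho(x)$. Therefore $\Im g(z)\geq-\frac{11}{10}\rho(x)$, and both $z$ and $g(z)$ lie in the good disc with centre $x$ and radius $2\rho(x)$. Thus
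\[
|\gamma(g(z))-\gamma(z)|\leq\eta\,\delta(z)\qquad(z\in\HH).
\]

Finally, $g(z+2\pi)=g(z)+2\pi$, and $g$ is the identity for $\Im z\leq-\eta$. So $g$ induces an embedding of $\D$ into itself. The cluster sets at points of $W$ have diameter less than $2\pi$, so passing to the disc does not change the kinds. The induced map satisfies \ref{t:1}--\ref{t:4}.
\end{proof}

We can now prove the results of Section~\ref{S:plan}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Necessity is Lemma~\ref{L:nec}. Assume \ref{C:A}, \ref{C:B} and~\ref{C:C}, and let $0<\eps<1/2$. Write $\T\setminus E_1$ as the union of closed sets $\emptyset=Z_0\subseteq Z_1\subseteq\dotsb$.

We construct embeddings $\gamma_k\colon\D\to\D$ and homeomorphisms $\Theta_k$ of $\C$, starting from $\gamma_0=\id$ and $\Theta_0=\id$, such that
\begin{itemize}
\item $f_k=\Theta_k\circ\gamma_k$ is univalent;
\item $\gamma_k$ is of the first kind on $\T\setminus Z_k$, and of the $m$-th kind on $E_m\cap Z_k$.
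\end{itemize}
Put $\delta_0=\eps/4$. Given $\gamma_{k-1}$ and $\Theta_{k-1}$, choose $0<\delta_k\leq\delta_{k-1}/2$ such that
\begin{equation}\label{E:inj}
|\Theta_{k-1}(w)-\Theta_{k-1}(w')|\geq8\delta_k\quad\text{if }w,w'\in\overline\D\text{ and }|w-w'|\geq1/k.
\end{equation}
Let $g_k$ be given by Lemma~\ref{L:step} for $Z=Z_{k-1}$, $Z'=Z_k$, $\gamma=\gamma_{k-1}$ and a number $\eta\leq\delta_k$ to be fixed below. Set $\gamma_k=\gamma_{k-1}\circ g_k$.

At points of $Z_{k-1}$, the maps $\gamma_k$ and $\gamma_{k-1}$ have the same cluster sets, by Lemma~\ref{L:step}\,\ref{t:2}. At all other points, the cluster sets of $g_k$ lie in $\D$, where $\gamma_{k-1}$ is continuous and injective. There $\gamma_k$ is of the same kind as~$g_k$. So $\gamma_k$ has the required kinds.

The embedding $\Theta_{k-1}\circ\gamma_k=f_{k-1}\circ g_k$ is $K_3$-quasiconformal. Let $\kappa$ be the complex dilatation of its inverse, extended by zero to~$\C$. By Lemma~\ref{L:step}\,\ref{t:1} and the injectivity of $g_k$, the function $\kappa$ vanishes almost everywhere outside
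\[
f_{k-1}\bigl(\{e^{-\eta}\leq|z|<1\}\bigr).
\]
Since $f_{k-1}$ is bounded and injective, the area of this set tends to $0$ with~$\eta$. The constant $K_3$ does not depend on~$\eta$. We can therefore fix $\eta$ so small that the homeomorphism $\Psi$ from Fact~\ref{F:Beltrami} satisfies $|\Psi(w)-w|\leq\delta_k$ on $\Theta_{k-1}(\overline\D)$. Put $\Theta_k=\Psi\circ\Theta_{k-1}$. Then $f_k=\Psi\circ f_{k-1}\circ g_k$ is holomorphic and injective, which completes the induction.

We have $|\gamma_k-\gamma_{k-1}|\leq\delta_k$ on $\D$ and $|\Theta_k-\Theta_{k-1}|\leq\delta_k$ on $\overline\D$. Hence $\gamma_k$ converges uniformly to a map $\gamma\colon\D\to\overline\D$, and $\Theta_k$ converges uniformly on $\overline\D$ to a continuous map~$\Theta$. Since $|\Theta-\Theta_{k-1}|\leq2\delta_k$ for all $k$, inequality~\eqref{E:inj} shows that $\Theta$ is injective on~$\overline\D$.

The function $f=\Theta\circ\gamma$ is the uniform limit of the $f_k$, and $|f(z)-z|\leq2\sum_{k\geq1}\delta_k<\eps$. In particular, $f$ is not constant, so it is univalent by Hurwitz's theorem. At every point of $\T$, it is of the same kind as~$\gIt remains to identify these kinds. If $\zeta\in E_1$, then every $\gamma_k$ has a limit at $\zeta$, and hence so does the uniform limit~$\gamma$. If $\zeta\in E_m$ with $m\geq2$, choose $k$ with $\zeta\in Z_k$. Every term of the uniformly convergent series
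\[
\gamma-\gamma_k=\sum_{l>k}(\gamma_l-\gamma_{l-1})
\]
has limit $0$ at $\zeta$, by Lemma~\ref{L:step}\,\ref{t:2}. So $\gamma$ has the same cluster sets at $\zeta$ as $\gamma_k$, and it is of the $m$-th kind there. Thus $E_m(f)=E_m$ for all~$m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
We first recall Fej\'er's Tauberian theorem: if $f=\sum c_nz^n$ and $\sum n|c_n|^2<\infty$, then the series converges at $\zeta\in\T$ exactly when $f$ has a finite radial limit there. One direction is Abel's theorem. For the other, put $r_n=1-1/n$ and note that
\[
\Bigl|\sum_{k\leq n}c_k\zeta^k-f(r_n\zeta)\Bigr|\leq\frac1n\sum_{k\leq n}k|c_k|+\sum_{k>n}|c_k|r_n^k,
\]
which tends to $0$ by the Cauchy--Schwarz inequality.

Each of \ref{c:b} and \ref{c:d} implies \ref{c:a}, by Fact~\ref{F:Beurling} and formula~\eqref{E:Borel}. In that formula we use the Euclidean distance if only finite limits are admitted. For a bounded univalent function, $\pi\sum n|c_n|^2$ is the area of the image, so \ref{c:c} implies~\ref{c:d}.

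Assume \ref{c:a}, and write $E=\bigcup_kD_k$ with $G_\delta$ sets~$D_k$. Put
\[
N=\bigcup_k\overline{D_k},\qquad Y=\bigcup_k\bigl(\overline{D_k}\setminus D_k\bigr).
\]
Then $N$ is an $F_\sigma$ set, $Y\subseteq N$ is a meagre $F_\sigma$ set, and $N\setminus Y\subseteq E\subseteq N$. The partition
\[
E_1=\T\setminus N,\qquad E_2=Y\setminus E,\qquad E_3=N\setminus Y,\qquad E_4=Y\cap E
\]
has $E_1\cup E_3=\T\setminus Y$ and $E_3\cup E_4=E$, so it satisfies \ref{C:A}, \ref{C:B} and~\ref{C:C}. Theorem~\ref{T:main} provides a bounded univalent function that has no radial limit exactly on~$E$. This gives \ref{c:b}, and Fej\'er's theorem gives~\ref{c:c}.
\end{proof}

\end{document}
```

Erratum: in the proof of Theorem 2.1, the truncated sentence ending `as~$\g` should read: `At every point of $\T$, it is of the same kind as~$\gamma$.`
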